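\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bd}{\partial}
\newcommand{\glN}{\mathfrak{gl}_N}
\newcommand{\KhR}{\mathrm{KhR}_N}
\newcommand{\Sk}{\mathcal{S}^N_0}
\newcommand{\CC}[1]{\llbracket #1\rrbracket}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

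\begin{document}

\title[Simply connected 4-manifolds and link homology]{Skein lasagna modules of simply connected
4-manifolds are direct limits of link homologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in characteristic zero, the $\glN$ skein lasagna module of a compact simply connected
4-manifold with connected or empty boundary is a direct limit of Khovanov--Rozansky homologies of
links in the 3-sphere. Handles of every index are allowed. Consequently these invariants have skein
exact triangles, lifts to chain complexes, and Lee--Gornik spectral sequences. Exactness fails for
$S^1\times B^3$.

The proof engulfs the 1-handles in a ball and absorbs the 2-handles by means of the norm of a
Frobenius algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Crane and Frenkel \cite{CF} predicted that categorified quantum invariants would lead to an
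algebraic theory of smooth 4-manifolds. Morrison--Walker--Wedrich \cite{MWW} built such a theory
from the $\glN$ link homologies of Khovanov and Rozansky \cite{Kh,KR}. Their \emph{skein lasagna
module} $\Sk(W;L)$ is spanned by surfaces in a 4-manifold $W$ that bound a link $L\subset\bd W$, and
that may be interrupted by small balls carrying link homology classes. It has turned out to be a
strong invariant. Ren--Willis \cite{RW} used it to distinguish exotic compact 4-manifolds, and
OpenAI \cite{O} has announced that it detects exotic 4-spheres.

The invariant is defined by generators and relations, and link homology enters only after its chain
complex has been forgotten. Imposing relations is not an exact operation, so the main tools of link
homology have no evident counterparts. In \cite[\S 5.4]{MWW} the skein exact triangle is expected to
break down, and blob homology is offered as a remedy. A chain-level theory and deformation spectral
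sequences are left there as problems. Ren--Willis remark that they are unable to define a Lee
spectral sequence, and they recover the corresponding rank inequality for 2-handlebodies only.

In this article we show that all three tools are available whenever $W$ is simply connected. Let
$R_N=\Q[e_1,\dots,e_N]$ be the ground ring of equivariant $\glN$ homology. For a commutative
$R_N$-algebra $R$, write $\Sk(W;L,\alpha;R)$ for the summand of the skein module over $R$ that
belongs to a relative homology class $\alpha$. The ordinary rational theory is the case $R=\Q$.

\begin{thm}\label{thm:main}
Let $W$ be a compact, oriented, simply connected smooth 4-manifold whose boundary is connected or
empty. Let $L\subset\bd W$ be a framed oriented link, and let $\alpha\in H_2(W,L)$ have boundary
$[L]$. There are links $J_0,J_1,\dots$ in $S^3$, integers $d_n$, and $R_N$-linear combinations $c_n$
of dotted cobordisms from $J_n$ to $J_{n+1}$, such that
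\[
\Sk(W;L,\alpha;R)\;\cong\;\colim\Big(q^{d_0}\KhR(J_0;R)\xrightarrow{\,c_0\,}
q^{d_1}\KhR(J_1;R)\xrightarrow{\,c_1\,}\cdots\Big)
\]
for every commutative $R_N$-algebra $R$.
\end{thm}

The content of the theorem is that one sequence of links and cobordisms serves for all $R$. We prove
a stronger version, Theorem~\ref{thm:local}, in which the same sequence also serves for all local
modifications of $L$. Since direct limits are exact, homological algebra then passes from $S^3$ to
$W$.

Two ideas enter the proof. The geometric one is \emph{engulfing}: the 1-handles of $W$ lie in a
smooth ball $B$. The cores of the 2-handles run in and out of $B$ in a complicated way, and the links
$J_n$ are the intersections of $\bd B$ with parallel copies of these cores. The algebraic one is a
formula that brings any surface into a standard position along the cores, in a way that is eventually
independent of isotopies. It is built from the norm and the adjugate of the generic element of the
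Frobenius algebra of the unknot.

\subsection*{Exact triangles}
Let $L_+$ and $L_-$ be links in $\bd W$ that differ by a crossing change in a 3-ball. Let
$L_{\mathrm{or}}$ be the oriented resolution and $L_{\mathrm{th}}$ the resolution by a thick edge. In
\S\ref{sec:triangles} we extend the skein module to boundary conditions that contain a web, or a
complex of webs, in a 3-ball.

\begin{thm}\label{thm:triangle}
For $W$ as in Theorem~\ref{thm:main}, every distinguished triangle of complexes of webs in a 3-ball
of $\bd W$ induces a long exact sequence of skein modules. In particular, writing $\mathcal S^h$ for
the part of homological degree $h$, there are exact sequences
\begin{gather*}
\cdots\to q\,\mathcal S^h(L_{\mathrm{th}})\to\mathcal S^h(L_{\mathrm{or}})\to\mathcal S^h(L_+)\to
q\,\mathcal S^{h+1}(L_{\mathrm{th}})\to\cdots,\\
\cdots\to\mathcal S^h(L_-)\to\mathcal S^h(L_{\mathrm{or}})\to q^{-1}\mathcal S^h(L_{\mathrm{th}})\to
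\mathcal S^{h+1}(L_-)\to\cdots.
\end{gather*}
\end{thm}

The hypothesis on $\pi_1$ cannot be dropped. In \S\ref{sec:failure} we exhibit a skein triple in
$\bd(S^1\times B^3)$ for which exactness fails, as anticipated in \cite{MWW}.

\subsection*{Chain complexes}
A sequence of chain maps has a mapping telescope, and forming it needs no higher homotopies. This
gives a chain-level invariant whose homology is the skein module itself.

\begin{thm}\label{thm:chain}
For $(W,L,\alpha)$ as in Theorem~\ref{thm:main} there is a complex $\mathbf C(W;L,\alpha)$ of free
graded $R_N$-modules such that
\[
H\big(\mathbf C(W;L,\alpha)\otimes_{R_N}R\big)\cong\Sk(W;L,\alpha;R)
\]
for all $R$. Its homotopy type is a diffeomorphism invariant of $(W,L,\alpha)$.
\end{thm}

\subsection*{Deformations}
The deformation of Lee \cite{Lee} and Gornik \cite{Gor} replaces the relation $x^N=0$ by $x^N=1$. The
resulting skein module $\mathcal S^{\mathrm{Lee}}$ carries a quantum filtration, which is the source
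of the genus bounds in \cite{RW,MWW24}.

\begin{thm}\label{thm:lee}
For $(W,L,\alpha)$ as in Theorem~\ref{thm:main} there is a spectral sequence with first page
$\Sk(W;L,\alpha;\Q)$, whose limit page contains $\gr\mathcal S^{\mathrm{Lee}}(W;L,\alpha)$. In
particular, in every bidegree,
\[
\dim\Sk(W;L,\alpha;\Q)\;\geq\;\dim\gr\mathcal S^{\mathrm{Lee}}(W;L,\alpha).
\]
\end{thm}

The limit page is determined in \S\ref{sec:lee}. These results apply to all homotopy 4-spheres and to
all compact contractible 4-manifolds. For example, if the spheres of \cite{O} have the announced
properties, then their skein modules are also infinite-dimensional in homological degree $-1$
(Corollary~\ref{cor:spheres}). Nothing else in this article depends on that announcement.

\subsection*{Relations to other work}
Earlier formulas for skein lasagna modules include the following.
\begin{enumerate}
\item Manolescu--Neithalath \cite{MN} express the module of a 2-handlebody, built without 1- or
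3-handles, as a quotient of a sum of homologies of cables. Our analysis of surfaces crossing cocores
follows theirs.
\item For $N=2$, Hogancamp--Rose--Wedrich \cite{HRW} turn that quotient into a direct limit, using a
Kirby color. Thus Theorem~\ref{thm:main} is known for $N=2$, $R=\Q$ and 2-handlebodies, and this case
underlies the rank inequality of \cite{RW}. The idea of symmetrizing cables is taken from there. It
rests on theorems of Grigsby--Licata--Wehrli \cite{GLW} and Gorsky--Wedrich \cite{GW}.
\item Manolescu--Walker--Wedrich \cite{MaWW} treat arbitrary handle decompositions. A 1-handle
contributes a zeroth Hochschild homology, summed over all tangles, and a 3-handle contributes a
coequalizer. Neither operation is exact in general.
\item Ren--Sullivan--Wedrich--Willis--Zhang \cite{RSWWZ} deal with 1-handles for $N=2$ by changing
the invariant, so that whole 1-handlebodies are allowed as inputs; see also Montague--Sullivan
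\cite{MS}. Here we keep the original invariant.
\end{enumerate}
Engulfing low-dimensional skeleta is a classical technique, going back to Stallings \cite{St}.

\subsection*{What is not proved}
Theorem~\ref{thm:main} is a structure theorem. It does not produce new exotic manifolds or relate
skein modules to gauge theory, and it gives no bound on how far along the sequence a class must be
followed before it dies. Our proof divides by factorials, so it says nothing in positive
characteristic. We do not compute the higher blob homology groups of \cite{MWW}, and we do not claim
that $\mathbf C$ is natural up to coherent homotopy.

\section{Technology}\label{sec:tech}

Manifolds are smooth and oriented, links and surfaces are framed and oriented, and corners are rounded
without comment.

\subsection{Link homology}
Fix $N\geq2$, grade $R_N$ by $\deg e_i=2i$, and put
\[
A=R_N[x]/(x^N-e_1x^{N-1}+\dots+(-1)^Ne_N).
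\]
A tangle $T$ has an equivariant complex $\CC{T}$ of webs and foams, which we normalize as in
\cite[\S 2.3]{MWW}. For a link $J$ we regard $\CC{J}$ as a bounded complex of free graded
$R_N$-modules, and we set $\KhR(J;R)=H(\CC{J}\otimes_{R_N}R)$. Statements about the quantum grading
apply when $R$ is graded. We use four known facts.

\begin{enumerate}
\item[(F1)] \emph{Functoriality} \cite{ETW}, \cite[Theorem 5.2 and Remark 2.2]{MWW}; see also
\cite{MWW24}. Tangle cobordisms induce chain maps. Up to homotopy these are functorial, isotopy
invariant and compatible with gluing tangles, and they do not depend on the framing of the surface.
Moreover, $\KhR(-;R)$ is a lasagna algebra. That is, a filling of a 4-ball with boundary $J$ has an
evaluation in $\KhR(J;R)$, which is invariant under isotopy and compatible with substitution.

\item[(F2)] \emph{Dots} \cite{ETW}. The homology of the unknot over $R_N$ is the Frobenius algebra
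$A$. Let $\eps$ be its counit, and let $b_k$, $b_k^\vee$ be homogeneous bases with
$\eps(b_kb_l^\vee)=\delta_{kl}$. Surfaces may carry dots labelled by elements of $A$, which slide and
multiply. An unknotted sphere with a dot $a$ evaluates to $\eps(a)$. A neck equals the sum over $k$
of the compressed surface, with dots $b_k$ and $b_k^\vee$ on the two sides.

\item[(F3)] \emph{Duality} \cite[Remark 6.2]{MWW}, compare \cite[Proposition 3.1]{CMW}. Let $J$ and
$J'$ be tangles with the same endpoints, and let $\overline J$ be the reflection of $J$ with reversed
orientation. Up to a grading shift, the module $\Hom^*(\CC{J},\CC{J'})$ of homotopy classes of chain
maps is $\KhR(\overline J\cup J';R_N)$. Composition of chain maps corresponds to the evident lasagna
operation.

\item[(F4)] \emph{Symmetry} \cite[\S 6]{GW}, and \cite{GLW} for $N=2$. If a link contains $n$ parallel
and equally oriented copies of a framed knot, then the braid group acts on its homology by moving
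these copies around each other. This action factors through the symmetric group. The theorem is
proved in \cite{GW} for all functorial theories of Khovanov--Rozansky type, which includes the ones
considered here.
\end{enumerate}

\subsection{Skein modules}
We recall \cite[\S 5.2]{MWW}. A \emph{filling} of $(W,L)$ consists of finitely many disjoint
\emph{input balls} in the interior of $W$, a surface in their complement which meets $\bd W$ in $L$,
and a label in $\KhR(J;R)$ for each link $J$ in which the surface meets an input ball. A dot is an
input ball whose link is an unknot. The skein module is the $R$-span of fillings, modulo isotopy rel
boundary, multilinearity in the labels, and \emph{substitution}. The last relation replaces the part
of a filling inside a ball by a single input ball, labelled by the evaluation of that part. A filling
with surface $\Sigma$ has the degree of its labels, shifted by $(1-N)\chi(\Sigma)$ in the quantum
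grading. It also has a class in $H_2(W,L)$, and the skein module splits accordingly.

The labels introduced in \S\ref{sec:eval} are all dots. They have homological degree zero, so they
cause no Koszul signs.

If $W$ is closed, deleting an open ball does not change the skein module, because fillings and their
isotopies can be pushed off a point \cite[Proposition 2.1]{MN}. \emph{From now on we assume that
$\bd W$ is non-empty and connected.}

\subsection{Spun crossings}
We need (F4) in a form that does not refer to a height function.

\begin{lem}\label{lem:spun}
Suppose that a filling of a 4-ball meets an embedded copy $E$ of $S^1\times B^3$ in $S^1\times t$,
where $t$ is a single crossing of two oriented strands. Then switching the crossing does not change
the evaluation.
\end{lem}

\begin{proof}
Whatever the orientations of the strands, we can write $B^3=D^2\times[0,1]$ so that $t$ is a braid
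generator $\sigma^{\pm1}$ with both strands pointing upwards. Shrink the input balls and make $E$
thin. A circle together with finitely many points in a 4-ball is unique up to isotopy. So we may
assume that $E=\nu(K)\times[s-\delta,s+\delta]$, where $K$ is an unknot in the concentric sphere of
radius $s$, and that this sphere encloses all input balls. The two normal framings of a circle are
realized by giving $K$ the framing $0$ or $1$. We may take the rest of the surface to be transverse
to this sphere, and hence a product in the shell. The evaluation now factors through the action of
$\sigma^{\pm1}$ on a link containing the 2-cable of $K$. By (F4) the two actions agree.
\end{proof}

\section{Evaluating fillings in the 3-sphere}\label{sec:eval}

Let $W$ be as in Theorem~\ref{thm:main}. Fix a 3-ball $D\subset\bd W$ whose boundary is transverse to
$L$, and write $L=T\cup L^\circ$ with $T=L\cap D$. We will let $T$ vary among all tangles with the
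given endpoints. The class $\alpha$ makes sense for all of them, as an element of
$H_2(W,L^\circ\cup D)$. Fix a collar of $\bd W$, and call its part $\tau=D\times[0,3]$ the
\emph{tube}, where $D=D\times\{0\}$. None of the choices in this section depends on $T$ or $R$.

\subsection{Reduction to handles of index at most two}
Choose a handle decomposition of $W$ with one 0-handle and no 4-handles. The cocores of the 3-handles
are properly embedded arcs, which we may assume to miss $L\cup\tau$. Deleting open neighborhoods of
them leaves a simply connected manifold $V\subset W$ with handles of index at most two.

\begin{lem}\label{lem:three}
There is an embedding $j\colon W\to V$ which is the identity near $L\cup\tau$. As a map to $W$, it is
isotopic to the identity through embeddings that are fixed near $L\cup\tau$.
\end{lem}

\begin{proof}
The space $\bd W\setminus(L\cup D)$ is connected, so we can join the endpoints of the cocores by
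disjoint arcs in it. The space $W\setminus\tau$ is simply connected, so each cocore is homotopic rel
endpoints to a push-off of the corresponding arc. For arcs in a 4-manifold, homotopy implies isotopy.
Thus, after an ambient isotopy that fixes the boundary and $\tau$, the cocores are parallel into the
boundary along disjoint half-disks, away from $L\cup\tau$. Pushing the boundary inwards across these
half-disks gives the embedding and the isotopy.
\end{proof}

It follows that $j$ induces a map from the skein module of $W$ to that of $V$, and that the inclusion
$V\subset W$ induces a left inverse.

\subsection{The game plan}
Let $C=C_1\cup\dots\cup C_m$ be the union of the cocores of the 2-handles of $V$. These are properly
embedded disks, which we may assume to miss $L\cup\tau$. Put $\alpha_i=j_*\alpha\cdot C_i$. Let $U$ be
the complement in $V$ of an open regular neighborhood of $\bd V\cup C$, consisting of a collar
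$\bd V\times[0,2)$ and tubular neighborhoods $\operatorname{int}D^2\times C_i$. Then $U$ is a union of
a 0-handle and 1-handles, and $U\cap\tau=D\times[2,3]$. We write $K_i=\bd D^2$ for the circle factor
of the solid torus $K_i\times C_i\subset\bd U$, ignoring the part of $C_i$ that lies in the collar.

Given finite sets of signed points $w_i\subset C_i$, we have the \emph{standard surface}
\[
P(w)=\big(L\times[0,2]\big)\cup\bigcup_i\big(D^2\times w_i\big)\;\subset\;
V\setminus\operatorname{int}U.
\]
The signs orient the disks, which carry the product framing. For each integer $r\geq0$ with
$Nr\geq\alpha_i$ for all $i$, fix a set $w_i(r)$ of $Nr$ positive and $Nr-\alpha_i$ negative points.
Write $P_r=P(w(r))$.

\begin{lem}\label{lem:engulf}
There is a 4-ball $B$ in the interior of $V$ such that $U\subset\operatorname{int}B$,
$B\cap\tau=D\times[1,3]$, and $\bd B$ is transverse to every $P_r$.
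\end{lem}

\begin{proof}
Take the 0-handle of $U$ to be a neighborhood of $D\times[2,3]$ in $U$. Let $B'$ be a slightly larger
ball containing it, with $B'\cap\tau=D\times[1,3]$. The cores of the 1-handles are arcs with endpoints
in $B'$. Since $V\setminus\tau$ is simply connected, an ambient isotopy that fixes $\bd V$, the
0-handle and $\tau$ moves them into $B'$. After making the 1-handles thin, it moves all of $U$ into
$B'$. Let $B$ be the preimage of $B'$. There are only countably many $P_r$, so a small perturbation
away from $\tau$ gives transversality.
\end{proof}

Write $\bd B=D\cup D'$, where $D$ stands for $D\times\{1\}$. Then $P_r\cap\bd B=T\cup J_r$ for a
tangle $J_r\subset D'$ that is independent of $T$. Let $F_r=P_r\setminus\operatorname{int}B$. Using
$B$ as the only input ball, we obtain maps
\[
\Phi_r\colon\KhR(T\cup J_r;R)\to\Sk(W;L,\alpha;R),\qquad v\mapsto[F_r(v)].
\]
The image does lie in the class $\alpha$. Indeed, $H_2(U)=0$, so a class in $H_2(V,L)$ with boundary
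$[L]$ is determined by its intersection numbers with the $C_i$.

Our aim is to construct a right inverse to the maps $\Phi_r$ that is well defined ``for large $r$''.

\begin{thm}\label{thm:eval}
There is an $R$-linear map
\[
\ev\colon\Sk(W;L,\alpha;R)\to\prod_r\KhR(T\cup J_r;R)\Big/\bigoplus_r\KhR(T\cup J_r;R)
\]
such that, if $(v_r)$ represents $\ev(y)$, then $\Phi_r(v_r)=y$ for all large $r$.
\end{thm}

We prove this in the next four subsections.

\subsection{Symmetrized cables}
Call a filling $G$ of $V$ \emph{generic} if its input balls miss $C$ and its surface is transverse to
$C$. Let $w=G\cap C$. Straighten $G$ near $\bd V\cup C$, and expand a thin neighborhood of that set
until it is the complement of $U$. This isotopes $G$ to
\[
G^\flat\cup P(w),
\]
where $G^\flat$ is a filling of $U$, well defined up to isotopy rel boundary.

A dotted tangle $t$ in $C_i\times[0,1]$ gives a dotted cobordism $K_i\times t$, which we can attach to
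a filling of $U$ inside a collar of $\bd U$. To lighten the notation, we describe the next
construction for a single index $i$ and omit that index. It is carried out for all $i$ at once, in
disjoint regions.

Let $H$ be a filling of $U$ with boundary $L\cup(K\times w)$. Suppose that $w$ has $p$ positive
points, which we order, and $p-\alpha_i$ negative points. Let $r\geq p$ and put $n=Nr-p$. Given
$a_1,\dots,a_p,z_1,\dots,z_n\in A$, form the following tangle $t$ from $w$ to $w(r)$.
\begin{enumerate}
\item Put the dot $a_k$ on the $k$-th positive strand.
\item Create $n$ small cups, with dots $z_1,\dots,z_n$. Each has one positive and one negative end.
\item Move all points to $w(r)$ along a braid that realizes a sign-preserving bijection $\pi$.
\end{enumerate}
Restrict the filling $H\cup(K\times t)\cup P_r$ to $B$ and evaluate it. By Lemma~\ref{lem:spun} the
result depends on the braid only through $\pi$. Now \emph{average over all $\pi$}. The average is
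multilinear in the dots. It does not depend on the positions or the order of the cups, since these can
be changed by a braid. Let $\Sym A$ be the symmetric algebra of the $R_N$-module $A$, and let
$\mu\colon A\to\Sym^1A$ be the identity. We have defined an element
\[
\langle H;\Theta\rangle_r\in\KhR(T\cup J_r;R),\qquad\text{linear in}\quad
\Theta=a_1\otimes\dots\otimes a_p\otimes\mu(z_1)\cdots\mu(z_n)\in A^{\otimes p}\otimes\Sym^nA.
\]
Let $\eta\colon\Sym A\to R_N$ be the algebra homomorphism with $\eta(\mu(a))=\eps(a)$.

\begin{lem}\label{lem:rules}
The following rules hold.
\begin{enumerate}
\item If $\beta$ is a braid, then $\langle H\cup(K\times\beta);\Theta\rangle_r=\langle
H;\Theta'\rangle_r$, where $\Theta'$ is obtained by permuting the factors of $A^{\otimes p}$ according
to $\beta$.
\item Let $\mathrm{cup}(a)$ be a cup with a dot $a$, whose positive end is ordered last. If
$r\geq p+1$, then
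\[
\langle H\cup(K\times\mathrm{cup}(a));\,a_1\otimes\dots\otimes a_{p+1}\otimes s\rangle_r
=\langle H;\,a_1\otimes\dots\otimes a_p\otimes\mu(a_{p+1}a)s\rangle_r.
\]
\item In the skein module of $V$, the filling $F_r(\langle H;\Theta\rangle_r)$ equals $H\cup P(w)$,
with its $p$ positive disks decorated by $(\id\otimes\eta)(\Theta)\in A^{\otimes p}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2), both sides are averages of the same evaluations over the same set of bijections. For
(3), substitution in $B$ identifies the left side with the average of the fillings
$H\cup(K\times t)\cup P_r$. In each of them the braid can be undone by moving the disks
$D^2\times\{\mathrm{pt}\}$ in the direction of the cocore. Each cup, together with its two disks, then
becomes a sphere $\bd(D^2\times\text{arc})$, which bounds a 3-ball disjoint from everything else. By
(F2) these spheres contribute $\eps(z_1)\cdots\eps(z_n)$. What remains is $H\cup P(w)$ with the dots
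$a_k$. The framings agree, because a framing of a disk is determined up to homotopy by its boundary
values.
\end{proof}

\subsection{The norm}
We want to choose $\Theta$ so that rule (2) replaces a dotted cup by the scalar $\eps(a)$. Consider
the algebra $A\otimes\Sym A$, which is free of rank $N$ over $\Sym A$. Extend $\eps$ and $\mu$ to
$\Sym A$-linear maps $A\otimes\Sym A\to\Sym A$. The element
\[
g=\sum_kb_k\otimes\mu(b_k^\vee)\in A\otimes\Sym^1A
\]
satisfies
\begin{equation}\label{eq:generic}
\eps(ga)=\mu(a)\qquad\text{for all }a\in A\otimes\Sym A.
\end{equation}
Let $\nu\in\Sym^NA$ be the determinant of multiplication by $g$. The adjugate of this operator is a
polynomial in it, by the Cayley--Hamilton theorem. Hence it is multiplication by an element
$\tilde g\in A\otimes\Sym^{N-1}A$, and $g\tilde g=\nu$.

\begin{defn}
For $r\geq p$ we put
\[
\Theta_{p,r}=\nu^{\,r-p}\,\tilde g^{\otimes p}\in A^{\otimes p}\otimes\Sym^{Nr-p}A,
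\]
where the tensor power is taken over $\Sym A$. For a generic filling $G$ of $V$ in the class
$j_*\alpha$, and for $r$ at least the number $p_i$ of its positive intersections with each $C_i$, we
put
\[
\ev_r(G)=\langle G^\flat;(\Theta_{p_i,r})_i\rangle_r.
\]
\end{defn}

\begin{example}
For $N=2$, $x^2=0$, $\eps(1)=0$ and $\eps(x)=1$, we have $g=\mu(x)+x\mu(1)$,
$\tilde g=\mu(x)-x\mu(1)$ and $\nu=\mu(x)^2$. So $\ev_r$ mostly adds dotted cups. The terms involving
$\mu(1)$ are corrections that make undotted cups vanish.
\end{example}

\begin{lem}\label{lem:norm}
With $H$ as above, the following hold.
\begin{enumerate}
\item $\langle H\cup(K\times\beta);\Theta_{p,r}\rangle_r=\langle H;\Theta_{p,r}\rangle_r$ for every
braid $\beta$.
\item $\langle H\cup(K\times\mathrm{cup}(a));\Theta_{p+1,r}\rangle_r=\eps(a)\langle
H;\Theta_{p,r}\rangle_r$ for $r\geq p+1$.
\item $[F_r(\ev_r(G))]=[G]$ whenever $\ev_r(G)$ is defined.
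\end{enumerate}
\end{lem}

\begin{proof}
We apply the corresponding parts of Lemma~\ref{lem:rules}. Part (1) holds because $\Theta_{p,r}$ is
symmetric in the $p$ factors. For (2), equation \eqref{eq:generic} gives
\[
\mu(\tilde ga)=\eps(g\tilde ga)=\eps(a)\nu.
\]
So contracting the last factor of $\Theta_{p+1,r}=\nu^{r-p-1}\tilde g^{\otimes(p+1)}$ yields
$\eps(a)\Theta_{p,r}$. For (3), note that $\eta$ sends $g$ to $\sum_k\eps(b_k^\vee)b_k=1$. It therefore
sends $\nu$ and $\tilde g$ to $1$, and $\Theta_{p,r}$ to $1^{\otimes p}$.
\end{proof}

\subsection{Isotopies}

\begin{prop}\label{prop:isotopy}
If two generic fillings $G_0$ and $G_1$ of $V$ are isotopic rel boundary, then $\ev_r(G_0)=\ev_r(G_1)$
for all large $r$.
\end{prop}

\begin{proof}
Shrinking an input ball of a generic filling is a substitution inside $U$, so it does not affect
$\ev_r$. During the isotopy the centers of the input balls trace out arcs, and we may assume that
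these miss the 2-dimensional set $C$. After shrinking, the input balls miss $C$ throughout. After a
further perturbation, the surface is transverse to $C$ except at finitely many times, when a pair of
intersection points of opposite signs is born or dies. Take $r$ larger than the number of intersection
points at any time.

Over an interval of times at which the surface is transverse to $C$, the intersection points trace out
a braid $\beta$. The filling $G^\flat$ changes by attaching $K\times\beta$, up to isotopy. By
Lemma~\ref{lem:norm}(1), $\ev_r$ is unchanged.

It remains to treat a birth, since a death is a birth in reverse. In local coordinates $u\in D^2$ and
$y\in C_i$, a birth is modelled on the family
\[
Q_s=\{u_1=y_1^2-s,\ y_2=0\},
\]
which misses $C_i=\{u=0\}$ for $s<0$ and meets it twice for $s>0$. Fix a small $s>0$, and let $G_+$ and
$G_-$ be the fillings at the times $s$ and $-2s$. Consider the 3-ball
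\[
Y=\{|u|\leq2s,\ y_2=0,\ y_1^2\leq u_1+s\}.
\]
Its boundary is the union of $Q_s\cap\{|u|\leq2s\}$ and a disk $\Delta\subset\{|u|=2s\}$. The disk
$\Delta$ misses $C$ and compresses $Q_s$. Compression produces two pieces. One is a copy of the sphere
$\bd Y$. It is isotopic, through surfaces transverse to $C$, to $\bd(D^2\times\text{arc})$, so it
contributes $K\times\mathrm{cup}$ to the filling of $U$. The other is isotopic to $Q_{-2s}$ in the
complement of $C$.

Let $G_-^\flat(b)$ denote $G_-^\flat$ with a dot $b$ on this sheet, and let $p$ be the number of
positive points of $G_-\cap C_i$. Cutting the neck along $\Delta$ and applying Lemma~\ref{lem:norm}(2)
gives
\begin{align*}
\ev_r(G_+)&=\sum_k\big\langle G_-^\flat(b_k)\cup(K\times\mathrm{cup}(b_k^\vee));\Theta_{p+1,r}\big\rangle_r\\
&=\sum_k\eps(b_k^\vee)\big\langle G_-^\flat(b_k);\Theta_{p,r}\big\rangle_r=\ev_r(G_-).
\end{align*}
The last step again uses $\sum_k\eps(b_k^\vee)b_k=1$.
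\end{proof}

\subsection{Proof of the evaluation theorem}
\begin{proof}[Proof of Theorem~\ref{thm:eval}]
Every filling of $V$ is isotopic to a generic filling $G$. By Proposition~\ref{prop:isotopy}, the
sequence $(\ev_r(G))_r$ is independent of the choice of $G$, up to finitely many terms. This
assignment is multilinear in the labels.

It also respects substitution. Given two fillings related by substitution in a ball, apply the same
ambient isotopy to both, so that the ball misses $C$ and both become generic. The substitution then
takes place in $U\subset B$, and the evaluations agree by (F1).

We thus have a map on the skein module of $V$, and we define $\ev$ as its composite with $j_*$. If $G$
is a generic filling isotopic to $j(G')$, then $\Phi_r(\ev_r(G))=[G']$ by Lemmas~\ref{lem:norm}(3)
and~\ref{lem:three}. The last assertion of the theorem follows by linearity.
\end{proof}

\section{The direct limit}\label{sec:limit}

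We now apply $\ev$ to the fillings $F_r(v)$ themselves. This produces the transition maps.

\subsection{Collared skeins}
\begin{defn}
A \emph{collared skein} $F$ is an unlabelled filling of $W$ in the class $\alpha$ with a single input
ball $B_F$, subject to two conditions. The ball $B_F$ meets $D\times[0,1]$ in $D\times\{1\}$, which is
part of $\bd B_F$. The surface meets $D\times[0,1]$ in $T\times[0,1]$ and is otherwise independent of
$T$.
\end{defn}

The input link of $F$ has the form $T\cup J$, and we call $J$ the \emph{input tangle}. Each $F_r$ is a
collared skein with input tangle $J_r$.

\begin{lem}\label{lem:cobordism}
Let $F$ be a collared skein with input tangle $J$. For all large $s$ there is an $R_N$-linear
combination $c^F_s$ of dotted tangle cobordisms from $J$ to $J_s$ with the following property. For all
$T$, all $R$ and all $v\in\KhR(T\cup J;R)$, we have $\Phi_s(c^F_sv)=[F(v)]$, and the sequence
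$(c^F_sv)_s$ represents $\ev[F(v)]$.
\end{lem}

\begin{proof}
The union of $j(B_F)$ and $D\times[0,1]$ is a 4-ball that meets $\bd V$ in $D$. By the uniqueness of
collars, an isotopy of $V$ rel boundary carries it onto $\tau$. We arrange that this isotopy stretches
$D\times[0,1]$ onto $D\times[0,\frac52]$ and carries $j(B_F)$ onto $D\times[\frac52,3]\subset U$. Now
perturb the surface outside $\tau$ to make it transverse to $C$. We obtain a generic filling $G(v)$,
and the passage to $G(v)^\flat$ only slides along $\tau$.

By definition, $\ev_s(G(v))$ is a linear combination of evaluations of fillings of $B$. Each of these
has one input ball labelled $v$, together with some dots, and its surface is a product of $T$ with an
interval inside the tube. The closure of $B\setminus\tau$ is a product $D'\times[0,1]$. The part of the
surface lying there is a dotted tangle cobordism from $J$ to $J_s$, independent of $T$, $R$ and $v$.
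Let $c^F_s$ be the resulting combination. The two properties follow from the definition of $\ev$ and
from Lemmas~\ref{lem:norm}(3) and~\ref{lem:three}.
\end{proof}

A priori, the meaning of ``large $r$'' in Theorem~\ref{thm:eval} depends on $T$, on $R$ and on the
element considered. Duality removes this dependence.

\begin{lem}\label{lem:yoneda}
Let $F$ and $F'$ be collared skeins with input tangles $J$ and $J'$. Let $c$ be a combination of dotted
cobordisms from $J$ to $J'$ such that $[F'(cv)]=[F(v)]$ for all $T$ and all
$v\in\KhR(T\cup J;R_N)$. Then, for all large $s$, the maps $c^{F'}_s\circ c$ and $c^F_s$ from $\CC{J}$
to $\CC{J_s}$ are homotopic.
\end{lem}

\begin{proof}
Take $T=\overline J$, and let $v$ correspond to the identity of $\CC{J}$ under (F3). The sequences
$(c^{F'}_scv)_s$ and $(c^F_sv)_s$ both represent $\ev[F(v)]$, so they agree for large $s$. Under (F3),
their terms are the homotopy classes of the two maps.
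\end{proof}

\subsection{Proof of the main theorem}
By (F3), a homotopy class $f\in\Hom^*(\CC{T},\CC{T'})$ can be used as the label of an input ball in a
collar of $D$. In this way $f$ induces a map from the skein module for $T\cup L^\circ$ to the one for
$T'\cup L^\circ$. Theorem~\ref{thm:main} is the case of fixed $T$ in the following statement.

\begin{thm}\label{thm:local}
There are integers $r_0<r_1<\cdots$ and combinations $c_n$ of dotted tangle cobordisms from $J_{r_n}$
to $J_{r_{n+1}}$ such that, for all $T$ and $R$, the maps $\Phi_{r_n}$ induce an isomorphism
\[
\colim_n\;q^{d_n}\KhR(T\cup J_{r_n};R)\xrightarrow{\;\cong\;}\Sk(W;T\cup L^\circ,\alpha;R),\qquad
d_n=(1-N)\chi(F_{r_n}).
\]
This isomorphism is natural for chain maps $\CC{T}\to\CC{T'}$.
\end{thm}

\begin{proof}
Write $c_{r,s}=c_s^{F_r}$, so that $\Phi_s\circ c_{r,s}=\Phi_r$. Lemma~\ref{lem:yoneda} shows that
$c_{s,u}\circ c_{r,s}\simeq c_{r,u}$ once $u$ is large in terms of $r$ and $s$. Choose the $r_n$
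inductively, taking $r_{m+1}$ so large that $c_{r_m,r_{m+1}}$ is defined and that
\[
c_{r_m,r_{m+1}}\circ c_{r_n,r_m}\simeq c_{r_n,r_{m+1}}\qquad\text{for all }n<m.
\]
Put $c_n=c_{r_n,r_{n+1}}$. The transition map from stage $n$ to stage $m$ is then $c_{r_n,r_m}$, for
every $T$ and $R$, and the $\Phi_{r_n}$ induce a map on the direct limit.

This map is surjective by Theorem~\ref{thm:eval}. For injectivity, suppose that $\Phi_{r_n}(v)=0$. The
sequence $(c_{r_n,s}v)_s$ represents $\ev(0)=0$. Hence $c_{r_n,r_m}v=0$ for large $m$, and $v$ vanishes
in the direct limit.

The shifts $d_n$ make the maps $\Phi_{r_n}$ preserve the bidegree. The same is true of the $c_n$: the
element $g$ has total dot degree $2(N-1)$, so the dots in $\Theta_{p,r}$ compensate exactly for the
Euler characteristic of the added spheres. For naturality, slide the input ball labelled $f$ along the
tube into $B$. By (F3) it acts there as $f\cup\id$.
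\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop:unique}
Given $(W,D,L^\circ,\alpha)$, the direct system $(q^{d_n}\CC{J_{r_n}},c_n)$ is independent of all
choices in the following sense. Any two such systems have subsequences that are the even and the odd
terms of a single direct system in the homotopy category.
\end{prop}

\begin{proof}
Mark a second set of choices with primes. We may use the same tube for both, by the uniqueness of
collars. Apply Lemma~\ref{lem:cobordism} for the primed choices to a skein $F_r$ of the first system.
This gives a map $u\colon\CC{J_r}\to\CC{J'_s}$ to a term of the second system, with
$\Phi'_su=\Phi_r$. Next put $u'=c^{F'_s}_{\tilde r}$, where $\tilde r$ is a large index of the first
system. By Lemma~\ref{lem:yoneda}, $u'u$ is homotopic to the transition map $c_{r,\tilde r}$. Exchange
the roles of the two systems and repeat.
\end{proof}

\section{Homological algebra for skein modules}

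\subsection{Exact triangles}\label{sec:triangles}
Let $X$ be a bounded complex of webs and foams in $D$, with the same boundary points as $T$. We define
\[
\Sk(W;X\cup L^\circ,\alpha;R)=\colim_n\;q^{d_n}H\big((X\cup\CC{J_{r_n}})\otimes_{R_N}R\big).
\]
By Proposition~\ref{prop:unique} this is independent of choices. By Theorem~\ref{thm:local} it agrees
with the usual skein module for $X=\CC{T}$, naturally in chain maps.

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
A distinguished triangle of complexes $X$ gives a long exact sequence at each stage $n$. These
sequences commute with the maps $c_n$, which act on the other tangle. Direct limits preserve
exactness. The two displayed sequences come from the description of each crossing as a two-term
complex in \cite[\S 2.3]{MWW}.
\end{proof}

\subsection{Chain complexes}
\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Take $D$ disjoint from $L$, so that the $J_r$ are links. Choose chain maps representing the $c_n$, and
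let $\mathbf C(W;L,\alpha)$ be the mapping telescope of the complexes $q^{d_n}\CC{J_{r_n}}$. Forming
telescopes commutes with $\otimes_{R_N}R$, and the homology of a telescope is the direct limit of the
homologies. This gives the stated formula.

The homotopy type of a telescope depends only on the direct system in the homotopy category, and it is
unchanged by passing to a subsequence \cite[Lemma 1.7.1]{Ne}. By Proposition~\ref{prop:unique} it is
therefore independent of the choices made for a given $D$. Any two balls $D$ in the connected manifold
$\bd W\setminus L$ are isotopic, so it is independent of $D$ as well.
\end{proof}

\subsection{Deformations}\label{sec:lee}
Let $R=\Q[t]$, with $\deg t=2N$ and with the $e_i$ specialized so that $x^N=t$. Write
\[
M=\Sk(W;L,\alpha;\Q[t]),\qquad\mathcal S=\Sk(W;L,\alpha;\Q).
\]
Let $M[t]$ be the kernel of $t$ on $M$, and let $M_{\mathrm{tor}}$ be the torsion submodule.
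Multiplication by $t$ is injective on $\mathbf C\otimes\Q[t]$. Theorem~\ref{thm:chain} therefore gives
a universal coefficient sequence
\begin{equation}\label{eq:uct}
0\to(M/tM)^{h,q}\to\mathcal S^{h,q}\xrightarrow{\;\bd\;}M[t]^{h+1,\,q-2N}\to0.
\end{equation}
In particular, $\mathcal S=0$ if and only if $t$ acts invertibly on $M$.

The same argument applies to $t-1$, which is injective on the graded module $M$. It shows that
$\mathcal S^{\mathrm{Lee}}=M/(t-1)M$. The quantum filtration is given by the images of
$\bigoplus_{q'\leq q}M^{*,q'}$. For $N=2$ this is the filtration of \cite{RW}, up to their
normalization of the gradings, because a filtered label lifts to a sum of homogeneous labels over
$\Q[t]$ of no greater degree. A homogeneous element of $M$ vanishes modulo $t-1$ exactly when it is
torsion. Hence
\begin{equation}\label{eq:gr}
\gr\mathcal S^{\mathrm{Lee}}=M/(tM+M_{\mathrm{tor}}).
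\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lee}]
The sequence \eqref{eq:uct} is an exact couple $M\xrightarrow{t}M\to\mathcal S\xrightarrow{\bd}M$. Its
spectral sequence has first page $\mathcal S$, and its $k$-th differential has bidegree $(1,-2Nk)$.
The permanent cycles are $\bd^{-1}(\bigcap_kt^kM)$, and the eventual boundaries are the image of
$M_{\mathrm{tor}}$. With \eqref{eq:gr} we obtain a short exact sequence
\[
0\to\gr\mathcal S^{\mathrm{Lee}}\to E_\infty\to M[t]\cap\bigcap_kt^kM\to0.\qedhere
\]
\end{proof}

We finish this section with two consequences for homotopy spheres. The lasagna $s$-invariant $s(Y;0)$
of \cite{RW} is the filtration degree of the empty filling in $\mathcal S^{\mathrm{Lee}}(Y)$.

\begin{cor}\label{cor:spheres}
Let $N=2$ and let $Y$ be a homotopy 4-sphere.
\begin{enumerate}
\item If the empty filling vanishes in $\mathcal S^2_0(Y;\Q)$, then $s(Y;0)\leq-4$.
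\item If $d$ closed surfaces in $Y$ are linearly independent in $\mathcal S^2_0(Y;\Q)$, then this
module has dimension at least $d-1$ in homological degree $-1$.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1), the injectivity in \eqref{eq:uct} shows that the empty filling lies in $tM$. It therefore
has filtration degree at most $-4$.

For (2), recall from \cite{RW} that $\mathcal S^{\mathrm{Lee}}(Y)$ is one-dimensional, so $M$ has rank
one. The surfaces define homogeneous elements of $M$ in homological degree zero, which are independent
modulo $tM$. The submodule they generate needs $d$ generators and has rank at most one. So it has at
least $d-1$ cyclic torsion summands, and $M[t]$ has dimension at least $d-1$ in homological degree
zero. Now use the surjectivity in \eqref{eq:uct}.
\end{proof}

\begin{remark}
According to \cite[Theorem 1.1(1)]{O}, as quoted in \cite{AP,Sa}, there are homotopy spheres
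containing a torus whose collections of $k$ oppositely oriented parallel pairs, for $k\geq0$, are
linearly independent. If so, part (2) shows that their modules are infinite-dimensional in homological
degree $-1$. It is not known whether these classes stay independent after connected sum with an
arbitrary homotopy sphere $Y$; see \cite[\S 5]{Sa}. They do if the empty filling of $Y$ is non-zero. By
part (1) it suffices that $s(Y;0)=0$.
\end{remark}

\section{A 1-handle that cannot be engulfed}\label{sec:failure}

In this section $N=2$ and $R=\Q$, and we write $A=\Q[x]/(x^2)$. Let $W=S^1\times B^3$, and let $L$ be
the product of $S^1$ with two points of opposite signs. Let $D$ meet $L$ in a single trivial arc.

The complex of a tangle with two endpoints is a bounded complex of free graded $A$-modules, and
composition of such tangles is the tensor product over $A$. Let $\mathcal S(X)$ be the skein module in
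which the arc in $D$ is replaced by a tangle with complex $X$. The 1-handle formula of
\cite[\S 4]{MaWW} reads
\begin{equation}\label{eq:trace}
\mathcal S(X)\cong\bigoplus_Z\Hom^*(Z,X\otimes Z)\Big/\big(f\circ h\sim\pm(1\otimes h)\circ f\big).
\end{equation}
Here $Z$ and $Z'$ range over the complexes of tangles with two endpoints, $h\colon Z\to Z'$ and
$f\colon Z'\to X\otimes Z$ are homogeneous, and the sign is the Koszul sign. The quotient is unchanged
if we also allow direct summands of such complexes as $Z$, and the formula extends to direct summands
$X$.

Let $X_1=A\oplus A\theta$, with $d\theta=x$, be the cone of $x$. Let $i\colon A\to X_1$ be the
inclusion. Up to shifts, the long positive trefoil has complex $A\oplus X_1$. The two resolutions of
one of its crossings have complexes $A$ and $A\oplus A$, those of the unknot and of the Hopf link. The
skein triangle for this crossing is the direct sum of a trivial triangle and
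\[
A\xrightarrow{\;x\;}A\xrightarrow{\;i\;}X_1\to A[1].
\]

\begin{prop}
The sequence $\mathcal S(A)\xrightarrow{x}\mathcal S(A)\xrightarrow{i}\mathcal S(X_1)$ is not exact.
Hence Theorems~\ref{thm:triangle} and~\ref{thm:local} fail for $S^1\times B^3$.
\end{prop}

\begin{proof}
Consider the classes $[\id_A]$ and $[\id_{X_1}]$ in $\mathcal S(A)$. Their images in $\mathcal S(X_1)$
are $[i]$ and $[i\otimes1]$, where $i\otimes1\colon X_1\to X_1\otimes X_1$. Write $\theta_1$ and
$\theta_2$ for the generators in the two factors. Then $i\otimes1$ sends $1\mapsto1$ and
$\theta\mapsto\theta_2$, while $1\otimes i$ sends $1\mapsto1$ and $\theta\mapsto\theta_1$. Therefore
\[
i\otimes1=1\otimes i+z\circ\rho,
\]
where $\rho\colon X_1\to A$ takes the coefficient of $\theta$, and $z\colon A\to X_1\otimes X_1$ is
given by the cycle $\theta_2-\theta_1$. The relation in \eqref{eq:trace} gives $[1\otimes i]=\pm[i]$
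and $[z\circ\rho]=\pm[(1\otimes\rho)\circ z]=\pm[i]$. So there is an integer $k$ such that
\[
y=[\id_{X_1}]-k[\id_A]
\]
lies in the kernel of $i$.

Complexes of finitely generated free graded $A$-modules form a Krull--Schmidt category up to homotopy.
An endomorphism of bidegree zero acts on the multiplicity space of the shifts of the indecomposable
object $X_1$. The supertrace of this action, extended by zero in other bidegrees, respects the relation
in \eqref{eq:trace}. It thus defines a functional $\lambda$ on $\mathcal S(A)$, with
$\lambda[\id_{X_1}]=1$ and $\lambda[\id_A]=0$. Since $x$ is central and nilpotent, $\lambda$ vanishes on
$x\,\mathcal S(A)$. But $\lambda(y)=1$, so $y$ is not in the image of $x$.
\end{proof}

The class $[\id_{X_1}]$ comes from spinning a knotted arc around the circle. When that circle lies in
a ball, the evaluation in the ball replaces the spun complex by its Euler characteristic. This is the
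relation that engulfing supplies in the simply connected case.

\end{document}
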